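\documentclass[a4paper,11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}
\usepackage{tikz}
\usepackage{colortbl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\title{Tight Lower Bounds for Exact Emulators of Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}

The distances among $k$ terminals of a planar graph can be preserved exactly by a planar graph with $O(k^4)$ vertices, and even by a reweighted minor of this size. The best previous lower bound is $\Omega(k^2)$. We close this gap by constructing undirected planar graphs for which every planar graph with the same terminal distances has $\Omega(k^4)$ vertices. Hence the worst-case size of distance-preserving minors is $\Theta(k^4)$, for planar graphs and for general graphs. For terminals that lie on $f$ faces we get a lower bound of $\Omega(f^2k^2)$, which also matches a known upper bound. The proof combines strict Monge inequalities, which keep shortest paths apart in every emulator, with a construction that routes quadratically many paths through linearly many narrow gates.

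\end{abstract}

\section{Introduction}

Suppose that we need only the distances among $k$ \emph{terminals} of a large planar graph. A complete graph on the terminals stores these distances, but it is not planar, so algorithms for planar graphs no longer apply to it. A \emph{planar emulator} is a planar graph with edge lengths that contains the terminals and has exactly the same distances between them. A \emph{distance-preserving minor} is a minor of the input graph, with new edge lengths, that has the same distances between the terminals. The question is how many vertices such graphs need, as a function of $k$ alone.

Krauthgamer, Nguyen and Zondiner \cite{KNZ14} introduced distance-preserving minors and showed that every undirected graph has one with $O(k^4)$ vertices. They keep one shortest path for each pair of terminals and contract the vertices of degree two; the bound holds because two such paths branch at most twice, as in the distance preservers of Coppersmith and Elkin \cite{CE06}. For a planar input the result is a planar emulator. They also proved a lower bound of $\Omega(k^2)$ for minors of a grid, and left the gap between the two bounds open, for planar graphs as well as for general graphs.

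Goranci, Henzinger and Peng \cite{GHP20} and Chang and Ophelders \cite{CO20} gave planar emulators of size $O(k^2)$ when all the terminals lie on one face. Li, Tan and Zhang \cite{LTZ25} extended this to $O(f^2k^2)$ for terminals that lie on $f$ faces. For unrestricted terminals their bound is again $O(k^4)$. To our knowledge, no lower bound above $\Omega(k^2)$ was known for any of these problems.

Smaller representations exist if we relax the requirements. With a distortion of $1+\varepsilon$, for a fixed $\varepsilon>0$, planar graphs have minors of nearly quadratic size \cite{CGH16} and planar emulators of almost linear size \cite{CKT22}. The exact terminal distances of an unweighted planar graph with $n$ vertices can be encoded in $\tilde O(\sqrt{kn})$ bits, if the encoding need not be a graph \cite{AGMW18}.

We show that neither the $O(k^4)$ bound nor the $O(f^2k^2)$ bound can be improved:

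\begin{itemize}
	\item Section \ref{sec:tracks}: A family of $\Omega(k^2)$ shortest paths that run through $O(k)$ narrow \emph{gates}. The paths come from the left, traverse a central zone side by side, and leave to the right. Any two of them use different gates somewhere on the left and somewhere on the right, and the distances between these four gates satisfy a strict Monge inequality.
	\item Section \ref{sec:main}: An undirected planar graph with $k$ terminals such that every planar emulator has $\Omega(k^4)$ vertices. The emulator may have any embedding, and it may even be directed. We cross two families from Sect.~\ref{sec:tracks}, and show that the terminal distances force each pair of paths, one from each family, to meet at a vertex of its own. This determines the worst-case size of planar emulators and of distance-preserving minors up to a constant factor.
	\item Section \ref{sec:faces}: A lower bound of $\Omega(f^2k^2)$ for terminals on $f$ faces, for every $f \leq k$ above an absolute constant. It follows from the same graph with different parameters.
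\end{itemize}

Table \ref{table:sum} compares the old and the new bounds.

\begin{table}[t]
	\centering
	\small
	\begin{tabular}{|c|c|c|c|}
		\hline
		Reference & Terminals & Representation & Number of vertices\\
		\hline
		\cite{KNZ14} & anywhere & minor, planar emulator & $O(k^4)$\\
		\cite{KNZ14} & anywhere & minor & $\Omega(k^2)$\\
		\rowcolor[gray]{0.9}
		Section \ref{sec:main} & anywhere & minor, planar emulator & $\Omega(k^4)$\\
		\cite{CO20,GHP20} & on one face & planar emulator & $O(k^2)$\\
		\cite{LTZ25} & on $f$ faces & planar emulator & $O(f^2k^2)$\\
		\rowcolor[gray]{0.9}
		Section \ref{sec:faces} & on $f$ faces & minor, planar emulator & $\Omega(f^2k^2)$\\
		\hline
	\end{tabular}
	\caption{Bounds for preserving the exact distances among $k$ terminals of an undirected planar graph.}
	\label{table:sum}
\end{table}

Our starting point is the use of the Monge property in planar distance queries, which began with Fakcharoenphol and Rao \cite{FR06}. Nussbaum \cite{N11} showed that the property also applies between two separate boundaries, once the shortest paths are classified by the way they pass around the holes. We also classify paths by their route among the holes and compare them between two separate boundaries, but we use the inequality in the opposite direction, to deduce from the distances that two paths cannot meet. Counting the intersections of two families of disjoint paths is the argument of \cite{KNZ14}. By itself it stops at $k^2$, since at most $k/2$ paths between terminals can be pairwise disjoint. Our paths are disjoint only in the central zone. Their layout was inspired by the constructions of long monotone paths in arrangements of Matou\v{s}ek \cite{M91} and of Balogh et al.~\cite{BRSSS04}. Confining curves by a frame that they may cross only at prescribed places is familiar from string graphs \cite{KM91}.

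\section{Preliminaries} \label{sec:pre}

Throughout, $G$ is an undirected planar graph with non-negative edge lengths and a set of terminals, and $d(s,t)$ is the distance between $s$ and $t$ in $G$. A \emph{planar emulator} of $G$ is a planar graph $G'$, directed or undirected, with non-negative edge lengths, that contains the terminals and in which the distance from $s$ to $t$ is $d(s,t)$ for all terminals $s,t$. We assume no relation between the embeddings of $G$ and $G'$. Minors of planar graphs are planar, so a lower bound for planar emulators holds for distance-preserving minors too.

Two paths \emph{meet} if they have a common vertex. We write $[N]$ for $\{0,\dots,N-1\}$.

\subsection{Rerouting} \label{sec:reroute}

Take shortest paths in $G'$ between several pairs of terminals, and break them into subpaths. Suppose that the subpaths can be reassembled into walks between other pairs of terminals, using each subpath once and in its own direction. Then the sum of $d$ over the new pairs is at most the sum of $d$ over the old pairs. We call this argument \emph{rerouting}. In the simplest case, if a shortest path from $s$ to $t$ meets a shortest path from $s'$ to $t'$, then
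\begin{equation} \label{eq:swap}
	d(s,t') + d(s',t) \leq d(s,t) + d(s',t').
\end{equation}
Hence, when \eqref{eq:swap} fails in $G$, the two paths are disjoint in every emulator.

\subsection{Interleaving Chords} \label{sec:chords}

The only external result that our lower bounds need is the following classical theorem.

\begin{theorem}[van Kampen \cite{vK33}, Hanani \cite{H34}] \label{thm:k33}
	For every continuous map from $K_{3,3}$ to the plane there are two edges without a common endpoint whose images intersect.
\end{theorem}

A \emph{chord} of a cycle is a path that has only its two ends on the cycle. Three disjoint chords \emph{interleave} if their six ends appear around the cycle in the order $1,2,3,1,2,3$. In this case the three chords and the six arcs of the cycle form a subdivision of $K_{3,3}$.

\subsection{Cuts and the Monge Property} \label{sec:cuts}

A \emph{cut} is a function $\chi:\mathbb{R}^2 \to \{0,1\}$ with a positive weight. It \emph{separates} two points if it has different values on them. Given a finite collection of cuts, let $\mu(u,v)$ be the total weight of the cuts that separate $u$ from $v$. This is a standard way to define a pseudometric \cite{DL97}. The triangle inequality holds for each cut by itself. Thus, if a cut of weight $w$ separates $u$ from both $a$ and $b$, then
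\begin{equation} \label{eq:detour}
	\mu(a,u) + \mu(u,b) \geq \mu(a,b) + 2w.
\end{equation}

For numbers $\alpha \leq \alpha'$ and $\beta \leq \beta'$ we have $|\alpha-\beta'| + |\alpha'-\beta| \geq |\alpha-\beta| + |\alpha'-\beta'|$. Suppose that $\chi(u) \leq \chi(u')$ and $\chi(v) \leq \chi(v')$ for every cut $\chi$, and that some cut of weight $w$ is $0$ on $u,v$ and $1$ on $u',v'$. Summing over the cuts gives the strict Monge inequality
\begin{equation} \label{eq:monge}
	\mu(u,v') + \mu(u',v) \geq \mu(u,v) + \mu(u',v') + 2w.
\end{equation}

\section{Many Tracks through Few Gates} \label{sec:tracks}

This section builds the curves that will be the shortest paths of our graph, and the cuts that define their lengths. The construction has two integer parameters $n,r \geq 1$. The case $r=1$ suffices for Sect.~\ref{sec:main}, and larger values are used in Sect.~\ref{sec:faces}.

\subsection{Words} \label{sec:words}

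Let $B_j = \prod_{t=0}^{j-1}(2^t+8)$, so that $B_0=1$, and let $m \geq 1$ be the largest integer with $B_{m-1} \leq n$. Set
\[
	A_1 = \lfloor n/4^{m-1} \rfloor, \quad C_1 = \lfloor n/B_{m-1} \rfloor, \qquad A_i = 4, \quad C_i = 2^{m-i} \quad (2 \leq i \leq m).
\]
A \emph{word} is a sequence $p = (p_1,\dots,p_{m+1})$ of \emph{digits}, where $p_i = (h_i,c_i) \in [A_i] \times [C_i]$ for $i \leq m$, and $p_{m+1} \in [r]$. We compare digits, and all other sequences, lexicographically. Let $W$ be the number of words. The first $i$ digits of $p$ define two integers $h^i(p)$ and $c^i(p)$, by $h^0(p) = c^0(p) = 0$ and
\[
	h^i(p) = 4\,h^{i-1}(p) + h_i, \qquad c^i(p) = (C_i+8)\,c^{i-1}(p) + c_i \qquad (1 \leq i \leq m).
\]
The base $C_i+8$ leaves eight values unused. This costs only a constant factor in the number of words, and it ensures that once a difference in $c$ catches up with a difference in $h$, it stays ahead.

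\begin{lemma} \label{lem:expand}
	For two words $p,q$, let $\eta_i = h^i(q)-h^i(p)$ and $\gamma_i = c^i(q)-c^i(p)$. Let $1 \leq i < m$.
	\begin{enumerate}[(i)]
		\item If $\eta_i \neq 0$ then $\eta_{i+1}$ is non-zero and has the same sign. The same holds for $\gamma$.
		\item If $\gamma_i \neq 0$ and $|\gamma_i| \geq |\eta_i|$, then $|\gamma_{i+1}| > |\eta_{i+1}|$.
	\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\eta_{i+1} - 4\eta_i| \leq 3$ and $|\gamma_{i+1} - (C_{i+1}+8)\gamma_i| \leq C_{i+1}-1$, which gives (i). Under the assumption of (ii) we get $|\gamma_{i+1}| \geq 8|\gamma_i|+1 > 4|\eta_i|+3 \geq |\eta_{i+1}|$.
\end{proof}

\subsection{Tracks, Gates and Dividers} \label{sec:layout}

For $1 \leq i \leq m+1$ and a sign $\epsilon \in \{+1,-1\}$, \emph{column $\epsilon i$} is the vertical segment of the plane with first coordinate $\epsilon(i+1)$ and second coordinate in $[-1,1]$. Let
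\[
	\sigma_{\epsilon i}(p) = h^{i-1}(p) + \epsilon\, c^{i-1}(p).
\]
We define two kinds of curves, by giving each curve a \emph{key} in every column.

Every word $p$ has a \emph{track}, whose key in column $\epsilon i$ is
\[
	(\sigma_{\epsilon i}(p),\, p_i,\, \dots,\, p_{m+1},\, 0).
\]
For every $1 \leq \ell \leq m+1$ and every word $p$ with $h_i = 3$ for all $\ell < i \leq m$, there is an \emph{upper divider of level $\ell$ based on $p$}. Its key in column $\epsilon i$ is
\[
	(\sigma_{\epsilon i}(p),\, p_i,\, \dots,\, p_\ell,\, +\infty) \quad \text{if } i \leq \ell, \qquad\qquad (\sigma_{\epsilon i}(p),\, +\infty) \quad \text{if } i > \ell.
\]
\emph{Lower dividers} are defined in the same way, with $h_i=0$ in place of $h_i=3$ and $-\infty$ in place of $+\infty$.

In each column we assign distinct interior points to the distinct keys, from bottom to top in increasing order. Every curve has the same key in columns $-1$ and $+1$, and we use the same heights in these two columns. Each curve is the polygonal line through its points, from column $-(m+1)$ to column $m+1$. We extend the dividers horizontally to infinity in both directions. All the curves are horizontal between columns $-1$ and $+1$. Two tracks may have the same point in a column, but a track and a divider never do.

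Group the points of the tracks in a column by the first two entries of their keys. The segment spanned by a group is a \emph{gate}; it may consist of one point. The gates of a column are disjoint, and each track visits one of them. The gates of columns $\pm(m+1)$ are single points, namely the ends of the tracks. We call all the other gates \emph{inner}. A direct count, given in Appendix \ref{apx:count}, shows that
\begin{equation} \label{eq:count}
	\text{there are $W = \Omega(rn^2)$ tracks, at most $26n$ inner gates, and at most $4rn$ ends.}
\end{equation}

\begin{lemma} \label{lem:once}
	A track changes sides with respect to a divider at most once.
\end{lemma}

\begin{proof}
Both curves are straight between consecutive columns, so it is enough to compare their keys. Consider the track of $q$ and a divider of level $\ell$ based on $p$, and define $\eta_i,\gamma_i$ as in Lemma \ref{lem:expand}. In column $\epsilon(i+1)$ the track is above the divider if $\eta_i+\epsilon\gamma_i > 0$, and below it if $\eta_i+\epsilon\gamma_i < 0$.

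First suppose that $p$ and $q$ differ within their first $\ell$ digits, and let $j$ be the first position where they differ. Assume that $q_j > p_j$; the other case is symmetric. In columns $-j,\dots,j$ the two keys agree up to digit $j$, so the track is above the divider there. If $j=m+1$ we are done. Otherwise, for $j \leq i \leq m$, call $(\epsilon,i)$ \emph{low} if $\eta_i+\epsilon\gamma_i \leq 0$. We claim that a low pair satisfies
\[
	\epsilon\gamma_i < 0 \qquad \text{and} \qquad |\gamma_i| \geq |\eta_i|.
\]
Since $q_j>p_j$, either $\eta_j>0$, or $\eta_j=0$ and $\gamma_j>0$. In the first case $\eta_i>0$ by Lemma \ref{lem:expand}(i). In the second case $|\gamma_i|>|\eta_i|$ by Lemma \ref{lem:expand}(ii). The claim follows in both cases. All the non-zero $\gamma_i$ have one sign, so all the low pairs have the same $\epsilon$. If there is no low pair then the track is above the divider in every column. Otherwise let $(\epsilon,i)$ be the low pair with the smallest $i$. By Lemma \ref{lem:expand}, $\eta_{i'}+\epsilon\gamma_{i'}<0$ for all $i'>i$. Thus the track is below the divider in all the columns on the outer side of column $\epsilon(i+1)$, and above it in all the columns on the other side. Whichever side it takes in column $\epsilon(i+1)$ itself, there is at most one change.

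Now suppose that $p$ and $q$ agree in their first $\ell$ digits. Assume that the divider is an upper divider; the case of a lower divider is symmetric. The track is below it in columns $-\ell,\dots,\ell$. For $\ell \leq i \leq m$, the track is above it in column $\epsilon(i+1)$ if and only if $\eta_i+\epsilon\gamma_i>0$. The entries $h_{\ell+1},\dots,h_m$ of $p$ are maximal, so $\eta_i \leq 0$, and the condition reads $\epsilon\gamma_i>|\eta_i|$. By Lemma \ref{lem:expand} this can hold for only one sign $\epsilon$, and once it holds for some $i$ it holds for all larger $i$. Again there is at most one change.
\end{proof}

\begin{lemma} \label{lem:dividers}
	Let $1 \leq i \leq m+1$.
	\begin{enumerate}[(i)]
		\item A gate of column $\pm i$ lies entirely on one side of every divider of level at most $i$.
		\item Every track lies between a lower and an upper divider of level $i$, such that in each of the columns $\pm i$ the gate of the track is the only gate between these dividers.
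	\end{enumerate}
\end{lemma}

\begin{proof}
In column $\pm i$, the key of a divider of level at most $i$ has an infinite second or third entry. Its comparison with the key of a track therefore depends only on the first two entries of the latter. This proves (i).

For (ii), let $q$ be the word of the track. Obtain $p$ from $q$ by setting $h_{i+1},\dots,h_m$ to $3$, and take the upper divider of level $i$ based on $p$. This change does not decrease any value $\sigma$, and it keeps the first $i$ digits. Hence the divider is above the track in every column, and its key in column $\epsilon i$ is $(\sigma_{\epsilon i}(q),q_i,+\infty)$. Setting the same entries to $0$ gives a lower divider below the track, with key $(\sigma_{\epsilon i}(q),q_i,-\infty)$.
\end{proof}

\subsection{The Lengths} \label{sec:lengths}

We call the columns, tracks, gates and dividers defined so far the \emph{horizontal family}. The \emph{vertical family} is its image under the reflection that exchanges the two coordinates. The gates lie in four \emph{arms}: the left arm $(-\infty,-2] \times (-1,1)$, the right arm $[2,\infty) \times (-1,1)$, and their reflections.

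Each divider of the horizontal family defines a cut, equal to $1$ exactly on the points strictly above it. The dividers of the vertical family define the reflected cuts. Let $N$ be the total number of dividers. We give a divider of level $\ell$ the weight
\[
	w_\ell = (8N)^{m+1-\ell},
\]
and we let $T$ be the total weight of the dividers. We add four more cuts of weight $2T$ each, called \emph{fences}. They are half-planes bounded by the four axis-parallel lines at distance $3/2$ from the origin. From now on $\mu$ is the pseudometric of all these cuts. Note that $\mu \leq 9T$ everywhere.

The \emph{core} is the plane graph formed by the union of the tracks and gates of both families, with a vertex at each point of a track in a column and at each crossing. An edge $uv$ of the core has length $\mu(u,v)$. By the triangle inequality, a path of the core from $u$ to $v$ has length at least $\mu(u,v)$. We summarize the construction as follows.

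\begin{lemma} \label{lem:core}
	The following statements hold in each of the two families.
	\begin{enumerate}[(i)]
		\item The length of a track or a gate with endpoints $u,v$ is $\mu(u,v)$.
		\item Two points $u,v$ of one gate of column $\pm i$ satisfy $\mu(u,v) \leq w_i/8$.
		\item If a track has ends $a,b$, and $u$ is in a gate of column $\pm i$ that the track does not visit, then $\mu(a,u)+\mu(u,b) \geq \mu(a,b)+2w_i$.
		\item Let $p,q$ be words that first differ at position $j$. Let $u_-,u_+$ be the points of the track of $p$ in columns $-j,+j$, and let $u'_-,u'_+$ be those of the track of $q$. Then
		\[
			\mu(u_-,u'_+) + \mu(u'_-,u_+) \geq \mu(u_-,u_+) + \mu(u'_-,u'_+) + 2w_j.
		\]
		\item Points $u,v$ in one arm have $\mu(u,v) \leq T$. Points in different arms have $4T \leq \mu(u,v) \leq 5T$.
	\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry we consider the horizontal family. For (i), we check that each cut changes its value at most once along a track. For the dividers of the same family this is Lemma \ref{lem:once}. The track moves from left to right at heights in $(-1,1)$. At these heights every divider of the vertical family is a vertical line, and every fence is either constant or bounded by a vertical line. Along a column, a divider of the horizontal family changes its value once, and all the other cuts are constant. This proves (i) for gates as well.

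By Lemma \ref{lem:dividers}(i), only dividers of level above $i$ can separate two points of a gate of column $\pm i$. Their total weight is at most $w_i/8$, which gives (ii). Part (iii) follows from \eqref{eq:detour}, since one of the two dividers of Lemma \ref{lem:dividers}(ii) separates $u$ from $a$ and $b$.

For (iv), assume that $p_j<q_j$. The words have the same value of $\sigma$ in each of the columns $\pm j$, so in both columns the gate of $q$ is different from the gate of $p$ and above it. Hence $\chi(u_-) \leq \chi(u'_-)$ and $\chi(u_+) \leq \chi(u'_+)$ for every cut $\chi$. The upper divider of level $j$ that Lemma \ref{lem:dividers}(ii) gives for the track of $p$ passes above $u_-,u_+$ and below $u'_-,u'_+$, so \eqref{eq:monge} applies.

Finally, no fence separates two points of one arm, and exactly two fences separate points of different arms. This gives (v).
\end{proof}

\section{Lower Bound for $k$ Terminals} \label{sec:main}

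We now surround the core with a frame of terminals. The distances between these terminals force every planar emulator to route the tracks through their gates. Lemma \ref{lem:core}(iv) then prevents two tracks of one family from sharing a crossing with the other family.

\subsection{The Graph} \label{sec:graph}

Let $\Gamma$ be the boundary of the cross formed by the rectangle $[-m-3,m+3] \times [-1,1]$ and its reflection. The core lies inside $\Gamma$. We obtain $G$ by adding terminals and two kinds of connections to the core. Let $L = 10T$, so $\mu<L$. A \emph{leg} is an edge of length $2L$ from a terminal to a vertex of the core, which we call the \emph{anchor} of the terminal. A \emph{rail} connects two terminals by a path of two edges, called \emph{bars}, of length $3L$ each. The \emph{midpoint} of a rail is also a terminal, and it has no other edges. We add the following parts for the horizontal family, and their reflections for the vertical family (see Fig.~\ref{fig:graph}):
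\begin{enumerate}[(i)]
	\item For each gate of columns $\pm(m+1)$, a terminal on the nearby vertical side of $\Gamma$, joined to the gate by a horizontal leg. These are the \emph{end terminals} of the tracks.
	\item For each inner gate, two terminals on its column, just below and just above it. They are joined by legs to the bottom and the top of the gate, respectively.
	\item For each column $\pm i$ with $i \leq m$, terminals at its two endpoints, which lie on $\Gamma$. Each remaining part of the column, outside the gates and their legs, becomes a rail.
	\item Terminals at the two \emph{marked corners} $(-m-3,1)$ and $(m+3,-1)$ of $\Gamma$.
\end{enumerate}
We turn every arc of $\Gamma$ between consecutive terminals into a rail. Last, we place an \emph{apex} terminal outside $\Gamma$ and connect it by rails, drawn outside $\Gamma$, to the four marked corners. Tracks intersect columns only at gates, so $G$ is planar. By \eqref{eq:count} it has $O(rn)$ terminals.

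\begin{figure}[t]
	\centering
	\begin{tikzpicture}[scale=0.5]
		\draw[thick] (-5,1)--(-1,1)--(-1,5)--(1,5)--(1,1)--(5,1)--(5,-1)--(1,-1)--(1,-5)--(-1,-5)--(-1,-1)--(-5,-1)--cycle;
		\foreach \t in {-3,-2,2,3} {
			\draw[dashed] (\t,-1)--(\t,1);
			\draw[dashed] (-1,\t)--(1,\t);
		}
		\draw (-5,0.5)--(-4,0.5)--(-3,0.2)--(-2,-0.3)--(2,-0.3)--(3,-0.4)--(4,-0.6)--(5,-0.6);
		\draw (-5,-0.6)--(-4,-0.6)--(-3,-0.3)--(-2,0.3)--(2,0.3)--(3,0.5)--(4,0.6)--(5,0.6);
		\draw (0.5,-5)--(0.5,-4)--(0.2,-3)--(-0.3,-2)--(-0.3,2)--(-0.4,3)--(-0.6,4)--(-0.6,5);
		\draw (-0.6,-5)--(-0.6,-4)--(-0.3,-3)--(0.3,-2)--(0.3,2)--(0.5,3)--(0.6,4)--(0.6,5);
		\fill (-5,1) circle (5pt) (5,-1) circle (5pt) (1,-5) circle (5pt) (-1,5) circle (5pt);
		\node at (3,1.7) {$\Gamma$};

		\draw (12,-4)--(12,4);
		\draw[line width=2.5pt] (12,-3)--(12,-2);
		\draw[line width=2.5pt] (12,2)--(12,3);
		\foreach \t in {-3.8,-1.2,0,1.2,3.8} { \fill (12,\t) circle (4pt); }
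		\draw (10,1.6)--(12,2)--(13,2.1);
		\draw (10,3.2)--(12,3)--(13,3.1);
		\draw (10,-1.7)--(12,-2)--(13,-1.9);
		\draw (10,-3.3)--(12,-3)--(13,-3.1);
		\node[right] at (13.2,2.5) {\small gate};
		\node[right] at (12.2,1.5) {\small leg};
		\node[right] at (12.2,0) {\small rail};
		\node[right] at (13.2,-2.5) {\small gate};
	\end{tikzpicture}
	\caption{Left: a sketch of $G$ with two tracks of each family. The columns with inner gates are \emph{dashed}, and the dots are the marked corners; the apex is omitted. Right: two consecutive gates of a column, with terminals shown as dots.}
	\label{fig:graph}
\end{figure}

A \emph{link} is a pair of terminals of one of three types: the two ends of a bar, the two terminals of an inner gate (a \emph{gate link}), or the two end terminals of a track (a \emph{track link}). When a terminal has a leg, we use it as an argument of $\mu$ in place of its anchor.

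\begin{lemma} \label{lem:dist}
	Let $s,t$ be distinct terminals.
	\begin{enumerate}[(i)]
		\item We have $d(s,t) \geq 3L$. If $s$ is the midpoint of a rail and $t$ is not on this rail, then $d(s,t) \geq 6L$.
		\item If $s$ and $t$ have legs then $d(s,t) \geq 4L+\mu(s,t)$, with equality for gate links and track links.
	\end{enumerate}
	In particular, the two terminals of any link are at distance less than $5L$.
\end{lemma}

\begin{proof}
A path between distinct terminals contains a bar or two legs, and a path from a midpoint begins with a bar to an end of its rail. This proves (i). For (ii), a simple path from $s$ to $t$ that contains a bar contains an entire rail, so its length is at least $6L>4L+\mu(s,t)$. No terminal has two legs, so any other simple path consists of the legs of $s$ and $t$ and a path in the core. Equality for gate links and track links follows from Lemma \ref{lem:core}(i).
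\end{proof}

Rerouting does not change the number of pairs. Hence, when we reroute gate links and track links into pairs of distinct terminals, the terms $4L$ cancel, and the sum of $\mu$ over the new pairs is at most the sum of $\mu$ over the old pairs.

\subsection{Shortest Paths in an Emulator} \label{sec:emulator}

Let $G'$ be a planar emulator of $G$, drawn in the plane. Direct the track links of the horizontal family from left to right, those of the vertical family from bottom to top, and the other links arbitrarily. For each link fix a simple shortest path of $G'$ in this direction. We call it the \emph{image} of the corresponding bar, gate or track.

A \emph{chain} is a path on the terminals composed of whole rails, gate links and track links. For example, $\Gamma$ is a closed chain, and every column with inner gates, as well as every track link, is a chain that is a chord of $\Gamma$.

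\begin{lemma} \label{lem:chords}
	If three chains are interleaving chords of $\Gamma$, then there are two links in two different chords, neither of them a bar, whose images meet.
\end{lemma}

\begin{proof}
The chords and $\Gamma$ form a subdivision of $K_{3,3}$, and the images of the links define a continuous map from it to the plane. By Theorem \ref{thm:k33}, two of its nine chains have no common terminal and contain links $(s,t)$ and $(s',t')$ whose images meet. Suppose that one of these links, say $(s,t)$, is a bar. Then $s$ or $t$ is the midpoint of a rail of the first chain, and $s',t'$ are not on this rail. By Lemma \ref{lem:dist}, $d(s,t')+d(s',t) \geq 9L$, whereas $d(s,t)+d(s',t')<3L+5L$. This contradicts \eqref{eq:swap}. So neither link is a bar, and since $\Gamma$ consists of bars, both chains are chords.
\end{proof}

We state the next three lemmas for the horizontal family. By symmetry they also hold with the two families exchanged.

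\begin{lemma} \label{lem:meet}
	The image of a horizontal track meets the image of every inner gate that the track visits, and the image of every vertical track.
\end{lemma}

\begin{proof}
Let $(a,b)$ be the link of the track, and let $Z$ be the chord from $(-m-3,1)$ through the apex to $(m+3,-1)$. Let $Y$ be either a column $\pm i$ of the horizontal family with $i \leq m$, or the link of a vertical track. Going clockwise around $\Gamma$ we encounter $a$, the first end of $Z$, the top of $Y$, $b$, the second end of $Z$, and the bottom of $Y$. So $(a,b)$, $Z$ and $Y$ interleave. Since $Z$ consists of bars, Lemma \ref{lem:chords} shows that the image of $(a,b)$ meets the image of a link of $Y$ that is not a bar. If $Y$ is a track link we are done.

If $Y$ is column $\pm i$, then this link is a gate link $(x,\bar x)$. By rerouting, $\mu(a,\bar x)+\mu(x,b) \leq \mu(a,b)+\mu(x,\bar x)$. With the triangle inequality and Lemma \ref{lem:core}(ii) we get
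\[
	\mu(a,\bar x)+\mu(\bar x,b) \leq \mu(a,b)+2\mu(x,\bar x) \leq \mu(a,b)+w_i/4.
\]
By Lemma \ref{lem:core}(iii), the gate is the one that the track visits.
\end{proof}

Next we show that the two families meet only between the left gates and the right gates.

\begin{lemma} \label{lem:order}
	Let $P$ be the image of a horizontal track, and let $v$ be a vertex of $P$ that is on the image of a vertical track. Let $z$ be a vertex of $P$ that is on the image of an inner gate of the horizontal family. If the gate is in the left arm then $z$ comes before $v$ on $P$, and if it is in the right arm then $z$ comes after $v$.
\end{lemma}

\begin{proof}
Let $(a,b)$, $(s,t)$ and $(x,\bar x)$ be the links of the horizontal track, the vertical track and the gate. By Lemma \ref{lem:core}(v), the sum of $\mu$ over these links is at most $5T+5T+T = 11T$. If the gate is in the left arm and $z$ does not come before $v$, we reroute the three images into
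\[
	a \to v \to t, \qquad s \to v \to z \to \bar x, \qquad x \to z \to b.
\]
If the gate is in the right arm and $z$ does not come after $v$, we reroute them into
\[
	a \to z \to \bar x, \qquad x \to z \to v \to t, \qquad s \to v \to b.
\]
In both cases each new pair has its anchors in two different arms. The sum of $\mu$ over the new pairs is then at least $12T$, a contradiction.
\end{proof}

\begin{lemma} \label{lem:distinct}
	A vertex on the image of a vertical track lies on the image of at most one horizontal track.
\end{lemma}

\begin{proof}
Suppose that such a vertex $v$ lies on the images $P,P'$ of the horizontal tracks of two distinct words $p,q$. Let $(a,b)$ and $(a',b')$ be their links. Let $j$ be the first position where $p$ and $q$ differ, and let $u_-,u_+,u'_-,u'_+$ be as in Lemma \ref{lem:core}(iv).

If $j=m+1$ then these four points are the anchors of $a,b,a',b'$. Rerouting at $v$ gives $\mu(a,b')+\mu(a',b) \leq \mu(a,b)+\mu(a',b')$, contrary to Lemma \ref{lem:core}(iv).

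Now let $j \leq m$. Let $(x,\bar x)$ and $(y,\bar y)$ be the links of the gates of $p$ in columns $-j$ and $+j$. By Lemma \ref{lem:meet} their images meet $P$, at vertices $z_-$ and $z_+$ respectively. By Lemma \ref{lem:order}, $P$ visits $z_-,v,z_+$ in this order. Define $(x',\bar x')$, $(y',\bar y')$, $z'_-$ and $z'_+$ in the same way for $q$. By Lemma \ref{lem:core}(ii), the sum of $\mu$ over the two track links and the four gate links is at most
\begin{equation} \label{eq:old}
	\mu(a,b)+\mu(a',b')+w_j/2.
\end{equation}
We reroute the six images into
\begin{align*}
	&a \to z_- \to \bar x, & &x \to z_- \to v \to z'_+ \to \bar y', & &y' \to z'_+ \to b',\\
	&a' \to z'_- \to \bar x', & &x' \to z'_- \to v \to z_+ \to \bar y, & &y \to z_+ \to b.
\end{align*}
In the sum of $\mu$ over the new pairs, replace each of the eight gate terminals by the point among $u_-,u_+,u'_-,u'_+$ that lies in its gate. Each replacement changes the sum by at most $w_j/8$. So the sum over the new pairs is at least
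\[
	\mu(a,u_-)+\mu(u_-,u'_+)+\mu(u'_+,b')+\mu(a',u'_-)+\mu(u'_-,u_+)+\mu(u_+,b)-w_j.
\]
By Lemma \ref{lem:core}(iv) and the triangle inequality, this is at least $\mu(a,b)+\mu(a',b')+w_j$. This exceeds \eqref{eq:old}, a contradiction.
\end{proof}

For each of the $W^2$ pairs of a horizontal and a vertical track, choose a vertex common to their images, which exists by Lemma \ref{lem:meet}. By Lemma \ref{lem:distinct}, applied to both families, the chosen vertex determines the pair. Thus, for all $n,r \geq 1$, the graph $G$ has $O(rn)$ terminals and each of its planar emulators has at least $W^2 = \Omega(r^2n^4)$ vertices.

The edge lengths of $G$ are integers. Contracting the edges of length zero and subdividing the others makes $G$ unweighted without changing the terminal distances. Given a sufficiently large $k$, we take $r=1$ and $n=\Theta(k)$ so that there are at most $k$ terminals, and we attach the missing terminals as leaves. For bounded $k$ the lower bound below is trivial. Together with the upper bound of \cite{KNZ14} we obtain:

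\begin{theorem} \label{thm:main}
	For every $k$ there is an unweighted undirected planar graph with $k$ terminals such that each of its planar emulators has $\Omega(k^4)$ vertices. Consequently, the worst-case number of vertices is $\Theta(k^4)$ for planar emulators of undirected planar graphs, for distance-preserving minors of undirected planar graphs, and for distance-preserving minors of general undirected graphs.
\end{theorem}

\section{Lower Bound for Terminals on $f$ Faces} \label{sec:faces}

This section uses the parameter $r$, which adds terminals without increasing the number of faces that are needed to cover them. In the graph $G$ of Sect.~\ref{sec:graph}, the rails of the apex divide the outside of $\Gamma$ into four faces, and these faces cover all the terminals on $\Gamma$. Every other terminal is the apex, the midpoint of one of its rails, a terminal of an inner gate, or the midpoint of a rail in a column. A column with $g \geq 1$ inner gates has $g+1$ rails, so by \eqref{eq:count} there are $O(n)$ such terminals. We cover each of them by a face of its own.

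Therefore there is an absolute constant $f_0$ such that $G$ has at most $f_0rn$ terminals, and they lie on at most $f_0n$ faces. Making $G$ unweighted as above preserves this property. For $f_0 \leq f \leq k$ we take $n = \lfloor f/f_0 \rfloor$ and $r = \lfloor k/f \rfloor$. Then $rn^2 = \Omega(fk)$, and the bound of Sect.~\ref{sec:emulator} matches the $O(f^2k^2)$ upper bound of \cite{LTZ25} for planar emulators:

\begin{theorem} \label{thm:faces}
	There is a constant $f_0$ such that for all $f_0 \leq f \leq k$ there is an unweighted undirected plane graph, with at most $k$ terminals that lie on at most $f$ faces, such that each of its planar emulators has $\Omega(f^2k^2)$ vertices.
\end{theorem}

\appendix

\section{The Numbers of Tracks and Gates in Section \ref{sec:tracks}} \label{apx:count}

Here we prove \eqref{eq:count}. We have $4^j \leq B_j$ for all $j$, so $4^{m-1} \leq B_{m-1} \leq n$. Hence $A_1,C_1 \geq 1$, and the rounding in each of their definitions loses at most a factor of two. The number of words is
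\[
	W = r \cdot A_1 4^{m-1} \cdot C_1 \prod_{t=0}^{m-2} 2^t
	\;\geq\; \frac{rn^2}{4} \prod_{t=0}^{m-2} \frac{2^t}{2^t+8}
	\;\geq\; \frac{rn^2}{4} \prod_{t=0}^{\infty} \frac{1}{1+8 \cdot 2^{-t}}.
\]
The last product is a positive constant, because $\sum_t 8 \cdot 2^{-t}$ converges. So $W = \Omega(rn^2)$.

In columns $\pm 1$ we have $\sigma=0$, so each of them has $A_1C_1$ gates. By the choice of $m$ we have $n<B_m$, which gives $C_1<2^{m-1}+8$. Therefore $A_1C_1 \leq n(2^{m-1}+8)/4^{m-1} \leq 9n$.

By induction on $i$, for every word $p$ and $1 \leq i \leq m$,
\[
	h^i(p) \in [A_1 4^{i-1}] \qquad \text{and} \qquad c^i(p) \in [C_1 B_{m-1}/B_{m-i}].
\]
Each of these two ranges consists of at most $n/4^{m-i}$ consecutive integers. Thus $\sigma$ takes at most $2n/4^{m-i}$ values in each of the columns $\pm(i+1)$.

A gate of column $\pm i$ is determined by the value of $\sigma$ and by the digit $p_i$. For $2 \leq i \leq m$ the number of gates in such a column is therefore at most
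\[
	\frac{2n}{4^{m-i+1}} \cdot 4 \cdot 2^{m-i} = \frac{2n}{2^{m-i}},
\]
and these numbers sum to at most $4n$. Counting both signs, there are at most $2(9n+4n) = 26n$ inner gates. Each of the columns $\pm(m+1)$ has at most $2n \cdot r$ gates, so there are at most $4rn$ ends.

\end{document}
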